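\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{remark}
\newtheorem*{rmk}{Remark}
\newcommand{\N}{\mathbf N}
\newcommand{\Qp}{\mathbf Q_{>0}}
\newcommand{\E}{\mathbf E}
\newcommand{\Prob}{\mathbf P}
\newcommand{\A}{\mathscr A}
\newcommand{\B}{\mathscr B}
\newcommand{\D}{\mathscr D}
\newcommand{\Q}{\mathscr Q}
\newcommand{\V}{\mathscr V}
\newcommand{\vm}{\mathbf m}
\DeclareMathOperator{\Po}{Po}
\DeclareMathOperator{\re}{Re}

\title{Common values of $\phi(n)$ and $\sigma(m)$, counted with multiplicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Write $R_f(v)$ for the number of solutions of $f(n)=v$. Ford and Pollack showed that almost no value of Euler's function $\phi$ is a value of the divisor sum $\sigma$, if each value is counted once. We prove that when values are counted with multiplicity, the two functions have asymptotically the same distribution: with explicit constants $c_\phi,c_\sigma>0$,
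\[ \sum_{v\le x}\Big|\frac{R_\phi(v)}{c_\phi}-\frac{R_\sigma(v)}{c_\sigma}\Big|=o(x). \]
In particular, the equation $\phi(n)=\sigma(m)$ is solvable in $m$ for almost every $n$, and in $n$ for almost every $m$. We also obtain an asymptotic formula for $R_\phi(\phi(n))$, valid for almost all $n$. The proof uses recent estimates of Hughes for shifted primes.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Summary of results}
Given $f\colon\N\to\N$, put $R_f(v):=\#\{n:f(n)=v\}$ and $\V_f:=f(\N)$, and let $V_f(x)$ count the elements of $\V_f$ up to $x$. Erd\H os \cite{E59} asked whether Euler's function $\phi$ and the divisor sum $\sigma$ share infinitely many values. Ford, Luca and Pomerance \cite{FLP10} proved that they do. They showed that the number $V_{\phi,\sigma}(x)$ of common values up to $x$ eventually exceeds $\exp((\log\log x)^c)$ for some $c>0$, and Garaev \cite{Ga} obtained this for every $c$. Ford and Pollack \cite{FP1} deduced $V_{\phi,\sigma}(x)=x/(\log x)^{1+o(1)}$ from a uniform prime tuples conjecture. In \cite{FP2} they proved an unconditional upper bound.

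\begin{thmA}[Ford and Pollack]
As $x\to\infty$, we have $V_{\phi,\sigma}(x)\le (V_\phi(x)+V_\sigma(x))/(\log\log x)^{1/2+o(1)}$.
\end{thmA}

Since $V_\phi(x)\asymp V_\sigma(x)$ by Ford's work \cite{F98}, the two images are almost disjoint. However, a typical element of $\V_\phi$ is quite different from the totient of a typical integer. Theorem A leaves open how often, for a given $n$, the equation $\phi(n)=\sigma(m)$ can be solved, and how many solutions it has. We answer both questions for almost all $n$.

It is classical (see \cite{E45,Ba,Dr}) that $\sum_{v\le x}R_f(v)\sim c_fx$ for $f\in\{\phi,\sigma\}$, where
\begin{equation}\label{eq:cf}
c_f:=\prod_p\Big(1-\frac1p\Big)\sum_{j\ge0}\frac1{f(p^j)}.
\end{equation}
Here $c_\phi=\zeta(2)\zeta(3)/\zeta(6)=1.943\ldots$ and $c_\sigma=0.672\ldots$. Our main theorem says that these constants account for the whole difference between $R_\phi$ and $R_\sigma$.

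\begin{thm}\label{thm:main}
As $x\to\infty$,
\[ \sum_{v\le x}\Big|\frac{R_\phi(v)}{c_\phi}-\frac{R_\sigma(v)}{c_\sigma}\Big|=o(x). \]
\end{thm}

Equivalently, choose $n$ uniformly subject to $\phi(n)\le x$, and $m$ uniformly subject to $\sigma(m)\le x$. Then the total variation distance between $\phi(n)$ and $\sigma(m)$ tends to zero.

\begin{cor}\label{cor:main}\mbox{}
\begin{enumerate}
\item[(i)] For all $n$ in a set of density $1$, we have $\phi(n)\in\V_\sigma$ and $\sigma(n)\in\V_\phi$. As $n\to\infty$ in this set, both $v=\phi(n)$ and $v=\sigma(n)$ satisfy
\[ R_\sigma(v)/R_\phi(v)\longrightarrow c_\sigma/c_\phi=0.346\ldots. \]
\item[(ii)] There is an injective map $\iota$ from a set of density $1$ into $\N$ with $\phi(\iota(m))=\sigma(m)$.
\item[(iii)] For every $\mathscr S\subset\N$, the set $\phi^{-1}(\mathscr S)$ has density $0$ if and only if $\sigma^{-1}(\mathscr S)$ does.
\end{enumerate}
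\end{cor}

To our knowledge, it was not known that $\phi(n)\in\V_\sigma$ for a positive proportion of $n$.

Theorem \ref{thm:main} comes from an asymptotic formula for the multiplicities themselves. Put
\begin{equation}\label{eq:g}
g(a):=\prod_{q\mid a}\frac{q}{q-1}\prod_{q\nmid a}\Big(1-\frac1{(q-1)^2}\Big),
\end{equation}
the products being over primes. The usual heuristic assigns the probability $g(a)/\log a$ to the primality of $a+1$, and also to that of $a-1$. This suggests comparing $R_f(v)$ with
\begin{equation}\label{eq:M}
M(v):=\sum_{k\ge0}\frac1{k!}\sum_{\substack{a_1\cdots a_k=v\\ a_1,\dots,a_k>1}}\ \prod_{i=1}^k\frac{g(a_i)}{\log a_i},
\end{equation}
a finite sum in which no number is required to be prime. The limit $c_M:=\lim_{s\downarrow1}(s-1)\sum_vM(v)v^{-s}$ exists and is positive (Lemma \ref{lem:basic}).

\begin{thm}\label{thm:model}
Let $\nu\in\{-1,1\}$. Let $f\colon\N\to\N$ be multiplicative, with $f(p)=p+\nu$ for all large primes $p$ and with $\sum_p\sum_{j\ge2}1/f(p^j)<\infty$. Then as $x\to\infty$,
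\[ \sum_{v\le x}\Big|R_f(v)-\frac{c_f}{c_M}M(v)\Big|=o(x). \]
The same holds if $R_f$ counts only squarefree $n$ and the terms $j\ge2$ are omitted from \eqref{eq:cf}.
\end{thm}

Thus $R_\phi(\phi(n))\sim(c_\phi/c_M)M(\phi(n))$ on a set of density $1$, and in Corollary \ref{cor:main}(i) one can find squarefree preimages. For comparison, Luca and Pollack \cite{LP} showed that $\log R_\phi(\phi(n))\asymp(\log\log n)^2\log\log\log n$ for almost all $n$.

Apart from classical sieve theory, we use two estimates for shifted primes, quoted as Theorem B below. They come from a recent preprint of Hughes \cite{Hu}, which is unrefereed; its author reports a Lean verification relative to standard results. Hughes builds on the determinant method of OpenAI \cite{OA} and of L\"u, Wang and Wu \cite{LWW}; see also Lichtman \cite{Li}. Our argument gives no rate for the $o(x)$ terms.

\subsection{Sketch}
Give $n$ the weight $f(n)^{-s}$, with $s$ slightly larger than $1$. Apart from prime powers, $f(n)$ then behaves like the product of the points of a Poisson process of shifted primes $p+\nu$, with about one point per unit on the $\log\log$ scale. We want to replace these points, from the smallest scale upward, by those of the model \eqref{eq:M}.

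A single shifted prime is far from the model in total variation, because shifted primes are sparse. It becomes close after multiplication by an independent random product of small primes, since one can then no longer tell which small primes came from which factor. This is proved in \S\ref{sec:smooth}. The points already replaced supply exactly such a random product for the later scales, and the errors are summable.

The difficulty is to start this process, since at the outset no point has been replaced. We show in \S\ref{sec:inv} that the distribution of the whole product is asymptotically unchanged when it is multiplied by any fixed integer. The first supply of small primes can therefore be inserted at no cost.

The parity problem enters here: the invariance would fail if Liouville's function were $1$ at every $p+\nu$. We first use an upper bound sieve (\S\ref{sec:sieve}) to show that products of eight shifted primes are spread over a set of positive measure. By the pigeonhole principle, the invariance then holds for a subgroup of $\Qp$ of finite index. This leaves finitely many fixed characters, which Theorem B rules out.

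\subsection*{Notation}
The letters $p,q,\ell$ denote primes, $\log_2:=\log\log$, and $\psi(n):=n/\phi(n)$. We write $\Omega(n)$ for the number of prime factors of $n$ with multiplicity, and $P^+(n)$ for the largest one, with $P^+(1)=1$. The sign $\nu\in\{-1,1\}$ is fixed throughout. Implied constants are absolute unless a dependence is indicated, except that in \S\ref{sec:final} they may depend on $f$.

\section{Preliminaries}

\subsection{Convolution tools}
We regard arithmetic functions as functions on the multiplicative group $\Qp$, with convolution $*$ and point masses $\delta_r$. Put $\|\alpha\|:=\sum_r|\alpha(r)|$ and $\langle\alpha\rangle:=\sum_r\alpha(r)$. The functions of finite norm form a commutative Banach algebra. A \emph{law} is a nonnegative function of norm $1$; convolution with a law does not increase norms. We write $\exp\alpha:=\sum_{j\ge0}\alpha^{*j}/j!$. If $\lambda\ge0$ has finite norm, then
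\[ \Po(\lambda):=\exp(\lambda-\langle\lambda\rangle\delta_1) \]
is a law, and $\Po(\lambda+\lambda')=\Po(\lambda)*\Po(\lambda')$.

For an arithmetic function $\alpha$, put $\alpha^{(s)}(v):=\alpha(v)v^{-s}$ and $(D\alpha)(v):=\alpha(v)\log v$. The first operation respects convolution, and the second is a derivation. Let $S$ be the indicator of $\{p+\nu:p>2\}$. Let $G(a):=g(a)/\log a$ for $a>1$, and $G(1):=0$. Then $M=\exp G$. We define
\[ U:=\exp S,\qquad \Delta:=DS-g, \]
and note that
\begin{equation}\label{eq:deriv}
DM=M*g,\qquad DU=U*DS.
\end{equation}

\begin{lem}\label{lem:basic}
We have $g=1*g_0$ with $g_0\ge0$. For $1<s\le2$,
\[ \|g^{(s)}\|=\frac1{s-1}+O(1),\qquad \|M^{(s)}\|\asymp\|U^{(s)}\|\asymp\frac1{s-1}, \]
and the limit $c_M$ exists. For $y\ge1$,
\begin{equation}\label{eq:cheb}
\sum_{v\le y}\big(M(v)+U(v)+|\Delta(v)|\big)\ll y.
\end{equation}
\end{lem}

\begin{proof}
Take $g_0(2d):=g(2)\prod_{q\mid d}(q-2)^{-1}$ for odd squarefree $d$, and $g_0:=0$ elsewhere. Then $g=1*g_0$. The series $\sum g_0(d)d^{-s}$ converges for $s>0$ and equals $1$ at $s=1$. This gives the estimate for $\|g^{(s)}\|$, and also $\sum_{a\le y}g(a)\le y$. Hence
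\[ \log\|M^{(s)}\|=\|G^{(s)}\|=\int_s^\infty\|g^{(t)}\|\,dt=\log\frac1{s-1}+\text{constant}+O(s-1). \]
Likewise $\log\|U^{(s)}\|=\|S^{(s)}\|=\log\frac1{s-1}+O(1)$. For $y\ge3$, the inequality $\log y\le\log v+y/v$ and \eqref{eq:deriv} give
\[ \log y\sum_{v\le y}M(v)\le 2y\sum_{v\le y}\frac{M(v)}v\ll y\log y. \]
The same argument applies to $U$, by Chebyshev's bound $\sum_{a\le y}DS(a)\ll y$. That bound also handles $\Delta$.
\end{proof}

\subsection{Shifted primes}\label{sec:bands}
For large $X$, put $L:=\log X$ and $w_i:=16^{i-1}L^{1/8}$. Let $N$ be maximal with $2w_N\le L^{1/4}$. The \emph{bands} are the sets of primes
\[ \B_i:=\{\ell:e^{w_i}<\ell\le e^{2w_i}\}\qquad(1\le i\le N). \]
We have
\begin{equation}\label{eq:bands}
2^N\asymp L^{1/32},\qquad \beta_i:=\sum_{\ell\in\B_i}\frac1\ell=\log2+O(1/w_i)\in[\tfrac12,1].
\end{equation}
For $I\subset\{1,\dots,N\}$, let $\D_I$ be the set of products of one prime from each $\B_i$ with $i\in I$. Let $\Lambda_w(n):=\prod_{q\le w}\frac q{q-1}$ if $n$ has no prime factor $\le w$, and $\Lambda_w(n):=0$ otherwise.

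\begin{thmB}[Hughes]
There are absolute constants $K\in\N$ and $B\ge7$ such that the following hold for large $X$, with $w=L^B$, uniformly over multiplicative functions $\xi$ with $|\xi|\le1$.
\begin{enumerate}
\item[(a)] We have
\[ \sum_{p\le X}\xi(p+\nu)\log p=\sum_{1<n\le X}\xi(n+\nu)\Lambda_w(n)+O(XL^{-1/4}). \]
\item[(b)] Uniformly over $T\subset\{1,\dots,N\}$ with $|T|=K$,
\[ \sum_{h\ge1}\Big|\sum_{\substack{d\in\D_T\\ X<dh-\nu\le2X}}\xi(d)\big(\Lambda(dh-\nu)-\Lambda_w(dh-\nu)\big)\Big|\ll XL^{-3}. \]
\end{enumerate}
\end{thmB}

Part (a) is \cite[Theorem 3]{Hu} with $\mathfrak a=1$ and $\eta=1/4$. Part (b) is the second estimate of \cite[Theorem 12]{Hu} with $c=2$, $\vartheta=1/4$, $\kappa=1/8$ and $A=3$. Both permit any sufficiently large fixed $B$. We use them only through the next two lemmas. The standard sieve results that we invoke can be found in \cite{FI}.

\begin{lem}\label{lem:char}
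If $\chi$ is a nontrivial character of $\Qp$ of finite order, then
\[ \sum_a\frac{S(a)(1-\re\chi(a))}a=\infty. \]
\end{lem}

\begin{proof}
Fix a prime $\ell$ with $\chi(\ell)\ne1$. By the fundamental lemma of the sieve, there are $\gg_\ell X/(\log w)^2$ integers $j\le X/3\ell$ for which neither $2j-\nu$ nor $2\ell j-\nu$ has a prime factor $\le w$. At least one of these two numbers $n$ has $\chi(n+\nu)\ne1$, and each $n$ arises from at most two $j$. Also $\Lambda_w(n)\gg\log w$. Applying Theorem B(a) with $\xi=1$ and with $\xi=\chi$, we find that for all large $X$,
\[ \sum_{p\le X}(1-\re\chi(p+\nu))\log p\gg_\chi\frac X{\log w}\gg\frac X{\log_2X}. \]
The lemma follows by partial summation, since $\int^\infty dX/(X\log X\log_2X)$ diverges.
\end{proof}

\begin{lem}\label{lem:bilinear}
Uniformly for $1\le s\le2$ and $|T|=K$,
\[ \sum_{h\ge1}\Big|\sum_{\substack{d\in\D_T\\X<dh\le2X}}\Delta^{(s)}(dh)\Big|\ll L^{-3}. \]
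\end{lem}

\begin{proof}
An integer $a\le3X$ has at most $L^K$ divisors in $\D_T$. So in Theorem B(b) we may change the range to $X<dh\le2X$, and change $\Lambda(dh-\nu)$ to $DS(dh)$, at a cost of $X^{1/2+o(1)}$. By Mellin inversion with a fixed smooth cutoff, $y^{-s}=\int m_s(\tau)y^{i\tau}\,d\tau$ for $1\le y\le2$, where $\int|m_s|\ll1$. Taking $y=dh/X$ and $\xi(d)=d^{i\tau}$, we obtain the asserted bound with $DS(a)-\Lambda_w(a-\nu)$ in place of $\Delta(a)$.

It remains to treat $\Lambda_w(a-\nu)-g(a)$. Fix $h$ and all the prime factors of $d$ but one, say $\ell$, and write $dh=m\ell$. Then $\ell$ runs over the primes of a subinterval of $(Y,2Y]$, where $Y=X/m$, and we may assume that $\log Y\gg L^{1/8}$. If $m$ is odd, then $\Lambda_w(m\ell-\nu)=g(m\ell)=0$.

If $m$ is even, we sift the numbers $m\ell-\nu$ by the primes $q\le w$ not dividing $m$. Each such $q$ removes one reduced class for $\ell$. The fundamental lemma with level $Y^{1/3}$ and the Bombieri--Vinogradov theorem give, uniformly in $m$ and in intervals $\mathscr J\subset(Y,2Y]$,
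\[ \sum_{\ell\in\mathscr J}\Lambda_w(m\ell-\nu)=g_w(m)\sum_{\ell\in\mathscr J}1+O(YL^{-5}). \]
Here $g_w$ is the product \eqref{eq:g} restricted to $q\le w$. We have $g_w(m)\ll\log L$ and $g(m\ell)=g_w(m)(1+O(L/w))$. Since $w\ge L^7$, we may replace $g_w(m)$ by $g(m\ell)$ inside the sum. Partial summation now gives
\[ \sum_\ell\frac{\Lambda_w(m\ell-\nu)-g(m\ell)}{(m\ell)^s}\ll\frac1{mL^5}. \]
By \eqref{eq:bands}, the sum of $1/m$ over the variables held fixed is $O(L)$.
\end{proof}

\section{A sieve estimate for products of eight shifted primes}\label{sec:sieve}

Let $z$ be large, and let $\Q$ be the set of primes in $[11,z]$. Let $C\ge4$ be an absolute constant, chosen in the next lemma. For even $u\in\N$, define $\A_u$ as the set of pairs $(m,b)$ such that
\begin{enumerate}
\item[(1)] $z<m\le z^{3C}$, and $m$ has no prime factor in $\Q$;
\item[(2)] $b\le z^C$, all prime factors of $b$ lie in $\Q$, and $\Omega(b)\ge\frac12\log_2z$;
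\item[(3)] $umb-\nu$ is prime.
\end{enumerate}
Note that the product $mb$ determines $m$ and $b$.

\begin{lem}\label{lem:mass}
If $C$ is large enough, then for every even $u$ and all $z\ge z_0(u)$,
\[ \sum_{(m,b)\in\A_u}\frac1{mb}\ge\frac{\psi(u)}2. \]
\end{lem}

\begin{proof}
Give the weight $1/n$ to each $n\in(z^C,z^{3C}]$ with $un-\nu$ prime. As $z\to\infty$ with $u$ fixed, the total weight is $\psi(u)\log3+o(1)$. Write $n=mb$, where $b$ is the part of $n$ composed of primes of $\Q$.

First discard those $n$ divisible by a prime power $q^j>z^2$ with $q\le z$. They have weight $O(C\log z/z)$. For a prime power $d\le z^2$, the Brun--Titchmarsh inequality shows that the $n$ divisible by $d$ have weight $\ll u/\phi(ud)\ll\psi(u)/d$, with a constant independent of $C$. So the remaining $n$ satisfy $\sum(\log b)/n\ll\psi(u)\log z$. If $C$ is large enough, those with $b>z^{C-1}$ therefore have weight at most $\psi(u)/4$, and we discard them too.

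The number of distinct prime factors of $p+\nu$ has normal order $\log_2p$ (see \cite{E35,Ha}). All but $O_u(1)$ of the prime factors of $un$ divide $b$. Hence the $n$ with $\Omega(b)<\frac12\log_2z$ have weight $o(1)$. Every $n$ that is left gives a pair in $\A_u$.
\end{proof}

Put $u_1:=u$ and $u_2=\dots=u_8:=2$. Choose independent random pairs $(m_i,b_i)\in\A_{u_i}$ for $1\le i\le8$, each with probability proportional to $1/m_ib_i$. Let $\Theta_u$ be the distribution of
\[ (\vm,v)=(m_1,\dots,m_8,\ b_1\cdots b_8). \]
We compare it with the measure
\[ \Upsilon(\vm,v):=\frac{8^{\Omega(v)}}{m_1\cdots m_8\,v\,(\log z)^8}, \]
where the $m_i$ satisfy (1) and $v$ is any integer composed of primes of $\Q$.

\begin{lem}\label{lem:energy}
There is an absolute integer $C_1$ such that for every even $u$ and all $z\ge z_0(u)$,
\[ \sum_{\vm,v}\Upsilon(\vm,v)\le C_1,\qquad\sum_{\vm,v}\frac{\Theta_u(\vm,v)^2}{\Upsilon(\vm,v)}\le C_1. \]
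\end{lem}

\begin{rmk}
What matters in \S\ref{sec:inv} is that neither $\Upsilon$ nor $C_1$ depends on $u$. Second moment bounds for products of shifted primes, proved by refining two factorizations, are familiar from \cite{MP,F98,FLP14}.
\end{rmk}

\begin{proof}
The first bound follows from Mertens' theorem. By Lemma \ref{lem:mass}, the second sum is
\begin{equation}\label{eq:energy}
\ll(\log z)^8\sum_{b_1\cdots b_8=b_1'\cdots b_8'}\ \prod_{i=1}^8\frac{8^{-\Omega(b_i)}}{b_i}\,\kappa_i(b_i,b_i').
\end{equation}
Here all the $b_i$ and $b_i'$ satisfy (2), and
\[ \kappa_i(b,b'):=\frac1{\psi(u_i)^2}\sum_{m:\ (m,b),(m,b')\in\A_{u_i}}\frac1m. \]
In this sum, $m$ avoids the class $0$ modulo each $q\in\Q$. It avoids two classes if $q\nmid u_ib$, and three if $q\nmid u_ibb'(b-b')$. The upper bound sieve, applied on $O(\log z)$ dyadic ranges of $m$, gives
\begin{equation}\label{eq:kappa}
\kappa_i(b,b)\ll\frac{\log_2z}{\log z},\qquad
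\kappa_i(b,b')\ll\frac{\psi(bb'|b-b'|)^2}{(\log z)^2}\quad(b\ne b').
\end{equation}

Consider the terms of \eqref{eq:energy} with $b_i=b_i'$ for exactly $j$ specified indices, and put $r:=8-j$. By (2), for each of these $j$ indices,
\[ \sum_{b_i}\frac{8^{-\Omega(b_i)}}{b_i}\ll(\log z)^{1-\frac12\log8}. \]
The remaining $b_i$ and $b_i'$ have equal products. They are therefore the row products and the column products of an $r\times r$ matrix $(c_{il})$ of integers composed of primes of $\Q$. For each entry,
\begin{equation}\label{eq:entry}
\sum_c\frac{8^{-\Omega(c)}}c\asymp(\log z)^{1/8}.
\end{equation}
Bound the factors $\psi$ in \eqref{eq:kappa} by $O(\log_2z)$. Then these terms contribute at most $(\log_2z)^{O(1)}$ times $\log z$ raised to the power
\[ 8-\tfrac j2\log8-2r+\tfrac{r^2}8\le j\big(1-\tfrac12\log8\big). \]
As $\log8>2$, the terms with $j\ge1$ contribute $o(1)$.

For $j=0$ the powers of $\log z$ cancel exactly, and we must average the factors $\psi$. Regard the $64$ entries as independent random variables, with probabilities proportional to the terms of \eqref{eq:entry}. Put $b=\prod_lc_{1l}$ and $b'=\prod_ic_{i1}$. Let $\mathscr H$ be the event that $b\ne b'$ and $b,b'\le z^C$. By symmetry and the arithmetic-geometric mean inequality, it suffices to prove
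\[ \E\big[\psi(bb'|b-b'|)^{16}\,1_{\mathscr H}\big]\ll1. \]
On $\mathscr H$, let $\eta$ be the largest divisor of $|b-b'|$ coprime to $bb'$. Then
\[ \psi(bb'|b-b'|)^{16}\le\psi(bb')^{32}+\psi(\eta)^{32}. \]
The events $q\mid bb'$ are independent and have probability $O(1/q)$, so $\E\,\psi(bb')^{32}\ll1$.

Put $c:=c_{12}$ and $y:=\exp(\sqrt{\log z})$. The event $P^+(c)\le y$ has probability $\ll(\log z)^{-1/16}$. Since $\psi(\eta)\ll\log_2z$, it may be ignored. Write $\psi(\eta)^{32}=\sum_{d\mid\eta}\gamma(d)$, where $\gamma\ge0$ is multiplicative, is supported on squarefree numbers, and satisfies $\gamma(q)\ll1/q$. Once the entries other than $c$ are fixed, the condition $d\mid\eta$ confines $c$ to at most one reduced class modulo $d$.

Write $c=c'\ell$ with $\ell=P^+(c)>y$, so that $\Prob(c=c'\ell)=\Prob(c=c')/8\ell$. Given $c'$, the prime $\ell$ lies in the interval $\mathscr J(c'):=(y,z]\cap[P^+(c'),z]$, and in at most one reduced class modulo $d$. If $d\le\sqrt y$, the Brun--Titchmarsh inequality gives
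\[ \Prob\big(\mathscr H,\ d\mid\eta,\ P^+(c)>y\big)\ll\frac1{\phi(d)}\sum_{c'}\Prob(c=c')\Big(1+\sum_{\ell\in\mathscr J(c')}\frac1{8\ell}\Big)\le\frac2{\phi(d)}. \]
If $d>\sqrt y$, the same probability is trivially $\ll1/y+(\log z)/d\ll y^{-1/3}$. Finally, $\sum_d\gamma(d)/\phi(d)$ converges, while $\sum_{d\le z^C}\gamma(d)\ll(\log z)^{O(1)}$. This proves the required bound.
\end{proof}

\section{Invariance under a fixed dilation}\label{sec:inv}

For $1\le y_0\le y$, put
\[ \lambda_{y_0,y}:=\sum_{y_0<a\le y}\frac{S(a)}{2a}\,\delta_a,\qquad \Xi(y_0,y):=\Po(\lambda_{y_0,y}). \]
Thus $\Xi(y_0,y)=\Xi(y_0,y_1)*\Xi(y_1,y)$ whenever $y_0\le y_1\le y$.

\begin{prop}\label{prop:inv}
For every $r\in\Qp$,
\begin{equation}\label{eq:inv}
\lim_{y\to\infty}\|(\delta_r-\delta_1)*\Xi(y_0,y)\|=0\qquad\text{for all }y_0\ge1.
\end{equation}
\end{prop}

Let $\Gamma$ be the set of $r$ for which \eqref{eq:inv} holds. It is a subgroup of $\Qp$, by the triangle inequality and the invariance of the norm under dilation. We prove in two steps that $\Gamma=\Qp$.

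\subsection{The index of $\Gamma$ is finite}
Elliott \cite{El74,El95} and Wirsing \cite{Wi} used sieve bounds to show that the shifted primes generate a large subgroup of $\Qp$. We need a version for distributions, which we obtain by combining Lemma \ref{lem:energy} with Mineka's coupling argument \cite{Mi}.

Put $R:=8C_1^2$, and suppose that $\Gamma$ has at least $R$ cosets. After clearing denominators, we obtain a set $\mathscr U$ of $R$ even integers lying in distinct cosets. For large $z$ and $u\in\mathscr U$, let $\mathscr E_u$ be the set where $\Theta_u\ge\Upsilon/2C_1$. The first bound of Lemma \ref{lem:energy} gives $\Theta_u(\mathscr E_u)\ge\frac12$. The second bound and Cauchy's inequality then give $\Upsilon(\mathscr E_u)\ge1/4C_1$. Hence
\[ \sum_{u<u'}\Upsilon(\mathscr E_u\cap\mathscr E_{u'})\ge\sum_u\Upsilon(\mathscr E_u)-\Upsilon\Big(\bigcup_u\mathscr E_u\Big)\ge C_1. \]
So for some pair $u\ne u'$, the measure $\min(\Theta_u,\Theta_{u'})$ has mass at least $1/2R^2$. Fix a pair for which this happens for an unbounded set of $z$, and consider only such $z$.

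Let $\mu$ be the image of $\min(\Theta_u,\Theta_{u'})$ under the map $(\vm,v)\mapsto2^7m_1\cdots m_8v$. Put $\lambda:=\lambda_{z,z^{5C}}$, so that $\|\lambda\|\ll1$. By Lemma \ref{lem:mass}, the law of the shifted prime $u_im_ib_i$ is pointwise at most $4u_i\lambda$. Therefore, pointwise,
\[ \delta_u*\mu\ll_u\lambda^{*8}\ll\Po(\lambda), \]
and the same holds with $u'$ in place of $u$. Put $r:=u'/u$ and $\varpi:=\frac12(\delta_1+\delta_r)$. Averaging the two inequalities, we find $\theta\in(0,1)$, independent of $z$, and laws $\mu_z,\mu_z'$ such that
\[ \Xi(z,z^{5C})=\theta\,\varpi*\mu_z+(1-\theta)\mu_z'. \]

Given $y_0$ and $n$, choose $n$ disjoint intervals $(z,z^{5C}]$ of this kind beyond $y_0$, and take $y$ beyond all of them. Multiplying out, we obtain
\[ \Xi(y_0,y)=\sum_{j=0}^n\binom nj\theta^j(1-\theta)^{n-j}\,\varpi^{*j}*\pi_j \]
for certain laws $\pi_j$. The binomial coefficients are unimodal, so
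\[ \|(\delta_r-\delta_1)*\varpi^{*j}\|=2^{1-j}\binom j{\lfloor j/2\rfloor}\ll(j+1)^{-1/2}. \]
Letting $n\to\infty$ shows that $r\in\Gamma$. This contradicts the choice of $\mathscr U$.

\subsection{The index of $\Gamma$ is one}
Fix $r$, $y_0$ and $\epsilon>0$. For each nontrivial character $\chi$ of the finite group $\Qp/\Gamma$, Lemma \ref{lem:char} shows that as $y_1\to\infty$,
\[ \Big|\sum_a\chi(a)\,\Xi(y_0,y_1)(a)\Big|=\exp\Big(-\sum_{y_0<a\le y_1}\frac{S(a)(1-\re\chi(a))}{2a}\Big)\longrightarrow0. \]
Thus the image of $\Xi(y_0,y_1)$ in $\Qp/\Gamma$ tends to the uniform law.

Choose coset representatives, and write $\bar a$ for the representative of $a$. Put $\alpha:=(\delta_r-\delta_1)*\Xi(y_0,y_1)$ and $\bar\alpha:=\sum_a\alpha(a)\delta_{\bar a}$. We can fix $y_1$ so that $\|\bar\alpha\|<\epsilon$. Then
\[ \|(\delta_r-\delta_1)*\Xi(y_0,y)\|\le\|\bar\alpha\|+\sum_a|\alpha(a)|\,\|(\delta_a-\delta_{\bar a})*\Xi(y_1,y)\|. \]
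Since $a/\bar a\in\Gamma$, the last sum tends to $0$ as $y\to\infty$, by dominated convergence. As $\epsilon$ was arbitrary, Proposition \ref{prop:inv} is proved. \qed

\section{Smoothing by small primes}\label{sec:smooth}

Lemma \ref{lem:basic} gives $\sum_{v\le x}|(\Delta*M)(v)|\ll x\log x$. In this section we save a power of $\log x$.

\begin{prop}\label{prop:smooth}
For $x\ge2$, we have $\sum_{v\le x}|(\Delta*M)(v)|\ll x(\log x)^{0.99}$.
\end{prop}

There are three stages. We discard integers with prime factors in too few bands, we show that the rest of $\Delta$ is nearly annihilated by a Poisson product of small primes, and we find such a product inside $M$. In the first two stages $X$ is large and the notation is that of \S\ref{sec:bands}.

\subsection{Discarding atypical integers}
Let $\omega_i(h)$ be the number of distinct primes of $\B_i$ dividing $h$. We use a weight of Ramar\'e type, as in \cite[Lemma 14]{Hu}:
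\[ \rho_I(h):=\prod_{i\in I}\frac1{1+\omega_i(h)}\prod_{i\notin I}1_{\omega_i(h)=0},\qquad
W(a):=\sum_{|I|\ge N/10}\ \sum_{\substack{dh=a\\ d\in\D_I}}\rho_I(h). \]
Only the set $I=I(a):=\{i:\omega_i(a)\ge1\}$ can contribute to $W(a)$. There are $\prod_{i\in I}\omega_i(a)$ choices of $d$, and $1+\omega_i(h)\ge\omega_i(a)$. Hence $0\le W\le1$. Moreover, $W(a)=1$ if $|I(a)|\ge N/10$ and no band prime divides $a$ twice.

\begin{lem}\label{lem:bad}
We have $\sum_{X<a\le2X}|\Delta(a)|(1-W(a))\ll XL^{-0.01}$.
\end{lem}

\begin{proof}
The multiples of squares of band primes contribute $\ll XL\exp(-L^{1/8})$. There are at most $2^{N/2}$ sets $I$ with $|I|<N/10$. For each of them, the upper bound sieve and \eqref{eq:bands} show that $I(a)=I$ for $\ll X2^{-0.9N}$ integers $a\in(X,2X]$, and for $\ll XL^{-1}2^{-0.9N}$ such integers with $a-\nu$ prime. Since $g(a)\le\psi(a)\ll\log L$, these $a$ contribute $\ll X2^{-0.4N}\log L\ll XL^{-0.01}$ in all.
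\end{proof}

\subsection{Convolution with a Poisson product}
Let $\Delta_X$ be the restriction of $\Delta W$ to $(X,2X]$. For $k>0$ and $z\ge2$, put
\[ \Pi_{k,z}:=\Po\Big(\sum_{\ell\le z}\frac k\ell\,\delta_\ell\Big). \]
This is the law of $b=\prod_{\ell\le z}\ell^{n_\ell}$, where the $n_\ell$ are independent Poisson variables with means $k/\ell$.

\begin{lem}\label{lem:noise}
There is an absolute integer $k$ such that, uniformly for $1\le s\le2$ and $z\ge\exp(L^{1/4})$,
\[ \|\Delta_X^{(s)}*\Pi_{k,z}\|\ll L^{-2}. \]
\end{lem}

\begin{proof}
Let $F$ be the sign of this convolution. With $b$ as above, put $\Phi(a):=\E F(ab)$. The norm equals
\begin{equation}\label{eq:dual}
\sum_{|I|\ge N/10}\ \sum_h\rho_I(h)\sum_{\substack{d\in\D_I\\X<dh\le2X}}\Delta^{(s)}(dh)\,\Phi(dh).
\end{equation}
Fix $I$ and $h$, and write $d=\prod_{i\in I}\ell_i$. Let the $\ell_i\in\B_i$ be independent of each other and of $b$, with $\Prob(\ell_i=\ell)=1/\beta_i\ell$. Let $E_i$ denote averaging over $\ell_i$. Hoeffding's orthogonal decomposition \cite{Ho} of the function $d\mapsto\Phi(dh)$ is
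\[ \Phi(dh)=\sum_{J\subset I}\Phi_J,\qquad\Phi_J:=\prod_{i\in J}(1-E_i)\prod_{i\in I\setminus J}E_i\ \Phi(dh). \]
We have $|\Phi_J|\le2^N$. For fixed $I$ and $h$, the function $\Phi_J$ depends only on the $\ell_i$ with $i\in J$, and it has mean zero in each of them. We insert the decomposition in \eqref{eq:dual} and treat each of the at most $3^N$ pairs $(I,J)$ separately.

Suppose first that $|I\setminus J|\ge K$, and choose $T\subset I\setminus J$ with $|T|=K$. Write $d=d'd''$ with $d'\in\D_{I\setminus T}$ and $d''\in\D_T$. Then $\Phi_J$ does not depend on $d''$. For each $h'$ we have $\sum_{d'h=h'}\rho_I(h)\le1$, by the argument that gave $W\le1$. So Lemma \ref{lem:bilinear}, applied to the variables $h'$ and $d''$, bounds the contribution of $(I,J)$ by $O(2^NL^{-3})$.

Otherwise $|J|>N/10-K\ge N/20$. We claim that
\begin{equation}\label{eq:chaos}
\E\,\Phi_J^2\le\prod_{i\in J}(k\beta_i)^{-1}.
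\end{equation}
Put $d_0:=\prod_{i\in I\setminus J}\ell_i$. For any bounded function $F_0$ and any $\ell\le z$, the Poisson distribution satisfies $(k/\ell)\E F_0(\ell b)=\E\,n_\ell F_0(b)$. Using orthogonality, and then this identity once for each $i\in J$, we get
\[ \E\,\Phi_J^2=\E\big[\Phi_J\,F(dhb)\big]=\prod_{i\in J}(k\beta_i)^{-1}\ \E\big[Y\,F(d_0hb)\big],\qquad
Y:=\sum_{d_1\in\D_J}\Phi_J(d_1)\prod_{\ell\mid d_1}n_\ell. \]
Since $\Phi_J$ has mean zero in each variable, $Y$ is unchanged when every $n_\ell$ is replaced by $n_\ell-k/\ell$. Its terms are then orthogonal, so that
\[ \E Y^2=\sum_{d_1\in\D_J}\Phi_J(d_1)^2\,\frac{k^{|J|}}{d_1}=\E\,\Phi_J^2\ \prod_{i\in J}k\beta_i. \]
Cauchy's inequality and the bound $|F|\le1$ now give \eqref{eq:chaos}.

In \eqref{eq:dual} we have $|\Delta^{(s)}(dh)|\ll L/dh$. By \eqref{eq:chaos} and \eqref{eq:bands}, the pair $(I,J)$ therefore contributes
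\[ \ll L\sum_{h\le2X}\frac1h\,(k/2)^{-N/40}\ll L^2(k/2)^{-N/40}. \]
Since $2^N\asymp L^{1/32}$, this is $O(L^{-3})$ when $k$ is a large enough absolute constant. Altogether, \eqref{eq:dual} is $\ll6^NL^{-3}\ll L^{-2}$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:smooth}}
We may assume that $x$ is large. Let $k$ be as in Lemma \ref{lem:noise}, and put
\[ z:=\exp((\log x)^{1/4}),\qquad s:=1+\frac1{\log x},\qquad s_1:=1+\frac1{\log z}. \]
For $s\le t\le s_1$, the identity $g=g_0*1$ and the Euler product give
\[ g^{(t)}=g_0^{(t)}*\exp\Big(\sum_\ell\sum_{j\ge1}\frac{\delta_{\ell^j}}{j\ell^{jt}}\Big). \]
Here $\ell^{-t}\ge1/3\ell$ for all $\ell\le z$. Hence $g^{(t)}$ is the convolution of $\Pi_{1/3,z}$ with a nonnegative function. The same is then true of
\[ \lambda:=\int_s^{s_1}g^{(t)}\,dt=G^{(s)}-G^{(s_1)}. \]
By Lemma \ref{lem:basic}, $\|\lambda\|=\frac34\log_2x+O(1)$. In the expansion
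\[ \Po(G^{(s)})=\Po(G^{(s_1)})*e^{-\|\lambda\|}\sum_{j\ge0}\frac{\lambda^{*j}}{j!}, \]
each term with $j\ge3k$ is the convolution of $\Pi_{k,z}$ with a nonnegative function. The other terms have total mass $\ll(\log x)^{-1/2}$. Multiplying by $\|M^{(s)}\|\asymp\log x$, we obtain $M=M_1+M_2$, where
\begin{equation}\label{eq:Msplit}
M_1^{(s)}=\Pi_{k,z}*\alpha,\qquad\|\alpha\|\ll\log x,\qquad\|M_2^{(s)}\|\ll(\log x)^{1/2}.
\end{equation}

Let $\Delta'$ be the sum of the $\Delta_X$ over those $X=x/2^j$, $j\ge1$, with $X\ge\exp(\sqrt{\log x})$. Write $\Delta=\Delta'+\Delta''$ on $[1,x]$. By \eqref{eq:cheb} and Lemma \ref{lem:bad},
\[ \sum_{v\le x}|(\Delta''*M)(v)|\ll x\sum_{a\le x}\frac{|\Delta''(a)|}a\ll x\Big(\sqrt{\log x}+\sum_X(\log X)^{-0.01}\Big)\ll x(\log x)^{0.99}. \]
By \eqref{eq:cheb} and \eqref{eq:Msplit},
\[ \sum_{v\le x}|(\Delta'*M_2)(v)|\ll x\sum_{v\le x}\frac{|M_2(v)|}v\ll x(\log x)^{1/2}. \]
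Finally, by \eqref{eq:Msplit} and Lemma \ref{lem:noise},
\[ \sum_{v\le x}|(\Delta'*M_1)(v)|\le x^s\|\alpha\|\sum_X\|\Delta_X^{(s)}*\Pi_{k,z}\|\ll x\log x\sum_X(\log X)^{-2}\ll x(\log x)^{1/2}. \]
Adding the three bounds proves the proposition. \qed

\section{Comparing multiplicities: Application of Propositions \ref{prop:inv} and \ref{prop:smooth}}\label{sec:final}

\subsection{Replacing the shifted primes by the model}

\begin{prop}\label{prop:log}
As $s\downarrow1$, we have $\|\Po(S^{(s)})-\Po(G^{(s)})\|\to0$. Also, for each fixed $\alpha$ of finite norm, $\|(\alpha-\langle\alpha\rangle\delta_1)*\Po(S^{(s)})\|\to0$.
\end{prop}

\begin{proof}
Fix $s_0\in(1,2]$. For $1<s<s_0$, put $\pi_s:=\Po(S^{(s)}-S^{(s_0)})$. Choose $y_0$ with $y_0^{1-s_0}\le\frac14$. Given $y$, we have $y^{1-s}\ge\frac34$ once $s$ is close enough to $1$. Then $S^{(s)}-S^{(s_0)}\ge\lambda_{y_0,y}$, so $\pi_s$ is the convolution of $\Xi(y_0,y)$ with a law. By Proposition \ref{prop:inv}, $\|(\delta_r-\delta_1)*\pi_s\|\to0$ for every $r$. Dominated convergence gives
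\begin{equation}\label{eq:absorb}
\lim_{s\downarrow1}\|(\alpha-\langle\alpha\rangle\delta_1)*\pi_s\|=0
\end{equation}
for each fixed $\alpha$ of finite norm. Since $\Po(S^{(s)})=\Po(S^{(s_0)})*\pi_s$, the second assertion follows.

For the first assertion we interpolate, in the manner of Lindeberg's method. For $s\le t\le s_0$, consider the law
\[ Z(t):=\Po(G^{(t)})*\Po(S^{(s)}-S^{(t)}). \]
We have $Z(s)=\Po(G^{(s)})$ and $Z(s_0)=\Po(G^{(s_0)})*\pi_s$. Taking $\alpha=\Po(G^{(s_0)})-\Po(S^{(s_0)})$ in \eqref{eq:absorb}, we see that
\begin{equation}\label{eq:start}
\lim_{s\downarrow1}\|Z(s_0)-\Po(S^{(s)})\|=0.
\end{equation}

The map $t\mapsto G^{(t)}-S^{(t)}$ is continuously differentiable in norm, with derivative $\Delta^{(t)}$. Hence
\[ Z'(t)=\big(\Delta^{(t)}-\langle\Delta^{(t)}\rangle\delta_1\big)*Z(t). \]
Since $\langle\Delta^{(t)}\rangle=\langle\Delta^{(t)}*\Po(G^{(t)})\rangle$, it follows that
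\[ \|Z'(t)\|\le2\|\Delta^{(t)}*\Po(G^{(t)})\|=\frac{2\|(\Delta*M)^{(t)}\|}{\|M^{(t)}\|}\ll(t-1)^{-0.99}. \]
In the last step we used Lemma \ref{lem:basic} and the bound $\|(\Delta*M)^{(t)}\|\ll(t-1)^{-1.99}$, which follows from Proposition \ref{prop:smooth} by partial summation. Integrating over $t$ and using \eqref{eq:start}, we obtain
\[ \limsup_{s\downarrow1}\|\Po(S^{(s)})-\Po(G^{(s)})\|\ll(s_0-1)^{0.01}. \]
Now let $s_0\downarrow1$.
\end{proof}

\subsection{Denouement}

\begin{proof}[Proof of Theorems \ref{thm:model} and \ref{thm:main}]
The function $R_f$ is the convolution over all $p$ of the local factors $F_p:=\sum_{j\ge0}\delta_{f(p^j)}$. In the squarefree case we keep only $j\le1$. Put $H_2:=F_2$, and $H_p:=F_p*\exp(-\delta_{p+\nu})$ for odd $p$. Each $H_p^{(1)}$ has finite norm, and for large $p$,
\[ \|H_p^{(1)}-\delta_1\|\ll\frac1{p^2}+\sum_{j\ge2}\frac1{f(p^j)}. \]
So the convolution $H$ of all the $H_p$ converges, $\|H^{(1)}\|<\infty$, and $R_f=H*U$. Thus
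\[ (s-1)R_f^{(s)}=(s-1)\|U^{(s)}\|\ H^{(s)}*\Po(S^{(s)}). \]

As $s\downarrow1$, the factor $(s-1)\|U^{(s)}\|$ stays bounded, and $H^{(s)}\to H^{(1)}$ in norm. By Proposition \ref{prop:log}, the right side differs by $o(1)$ in norm from a scalar multiple of $\Po(G^{(s)})$. Comparing total masses shows that the scalar tends to $\lim(s-1)\|R_f^{(s)}\|$, which is $c_f$ by the Euler product. Also $(s-1)M^{(s)}=(c_M+o(1))\Po(G^{(s)})$. Put $\mathcal E:=R_f-(c_f/c_M)M$. We have shown that $\|\mathcal E^{(s)}\|=o(1/(s-1))$. Taking $s=1+1/\log x$ gives
\begin{equation}\label{eq:logmean}
\sum_{v\le x}\frac{|\mathcal E(v)|}v=o(\log x).
\end{equation}

To remove the logarithmic weight, we use the device familiar from mean value theorems for multiplicative functions. By \eqref{eq:deriv},
\[ D\mathcal E=\mathcal E*DS+\frac{c_f}{c_M}\,\Delta*M+DH*U. \]
Sum absolute values over $v\le x$, and use $\log x\le\log v+x/v$. Chebyshev's bound, Proposition \ref{prop:smooth} and \eqref{eq:cheb} yield
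\[ \log x\sum_{v\le x}|\mathcal E(v)|\ll x\sum_{v\le x}\frac{|\mathcal E(v)|}v+x(\log x)^{0.99}+x\sum_{v\le x}\frac{|H(v)|\log v}v. \]
The first term is $o(x\log x)$ by \eqref{eq:logmean}. So is the last, because $\sum|H(v)|/v$ converges. This proves Theorem \ref{thm:model}. Applying it to $\phi$ and to $\sigma$ gives Theorem \ref{thm:main}, since $M$ does not depend on $\nu$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
The mean values of $\sigma(n)/n$ and $(n/\phi(n))^2$ are bounded. So for $y\ge1$, there are $O(x/y)$ integers $n\le x$ with $\sigma(n)>yx$, and $O(x/y)$ integers $n>yx$ with $\phi(n)\le x$. Also $\phi(n)\le n\le\sigma(n)$. It follows that for $f\in\{\phi,\sigma\}$ and any $\mathscr S\subset\N$,
\begin{equation}\label{eq:density}
f^{-1}(\mathscr S)\text{ has density }0\quad\Longleftrightarrow\quad\sum_{v\le x,\ v\in\mathscr S}R_f(v)=o(x).
\end{equation}
Together with Theorem \ref{thm:main}, this proves (iii).

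For small $\epsilon>0$, let $\mathscr S$ be the set of $v$ with
\[ \Big|R_\sigma(v)-\frac{c_\sigma}{c_\phi}R_\phi(v)\Big|>\epsilon\big(R_\phi(v)+R_\sigma(v)\big). \]
By Theorem \ref{thm:main} and \eqref{eq:density}, both $\phi^{-1}(\mathscr S)$ and $\sigma^{-1}(\mathscr S)$ have density $0$. If $v\in\V_\phi\cup\V_\sigma$ lies outside $\mathscr S$, then both multiplicities are positive, and $R_\sigma(v)/R_\phi(v)=c_\sigma/c_\phi+O(\epsilon)$. Letting $\epsilon\to0$ sufficiently slowly gives (i). The same argument gives the consequences stated after Theorem \ref{thm:model}.

Finally, $c_\sigma<c_\phi$, so by (i) the $m$ with $R_\sigma(\sigma(m))\le R_\phi(\sigma(m))$ form a set of density $1$. This set is a union of fibers $\sigma^{-1}(v)$. Mapping each of them injectively into $\phi^{-1}(v)$ proves (ii).
\end{proof}

\end{document}
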